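# One point sensor determines an active scalar equation or an incompressible fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** An active scalar on an unknown closed manifold is forced in an arbitrarily small open set. Its value is recorded at one time and at one unknown point, which may be far from the forcing. We prove that these data determine the manifold, the nonlocal drift operator, the dissipation operator and the position of the sensor. The dissipation may be fractional, local or absent. Apart from regularity, the only hypothesis is an irreducibility condition on the drift. This condition is necessary, and it holds for the generalized SQG and porous media equations. We also prove that one velocity component at one point determines a closed Riemannian manifold, for the Euler and Navier–Stokes equations in every dimension $n\ge2$. For inviscid scalars, every higher order linearization of the data at rest vanishes when the sensor is outside the forcing region. Our proof uses large forces and nonlinear control theory instead.

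## 1. Introduction

### 1.1 The problem

Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge 2$. Fields are smooth and real unless stated otherwise.

A **scalar system** $(M,R,A)$ is the equation
$$\partial_t\theta+R\theta\cdot\nabla\theta+A\theta=f. \tag{1}$$
Here $R$ is a linear map from functions to vector fields, and $X\cdot\nabla\theta=d\theta(X)$. We assume:

* **(H1)** The Schwartz kernel of $R$ is smooth off the diagonal, and $R=R'+R''$. The operator $R'$ is bounded on $H^s$ for all $s\ge0$. The operator $R''$ is zero, or is a classical pseudodifferential operator of order less than $1$ with purely imaginary principal symbol.
* **(H2)** $A$ is linear and continuous on $C^\infty(M)$. For some Riemannian metric, with $\|w\|_s=\|(1-\Delta)^{s/2}w\|_{L^2}$, we have $\langle Aw,w\rangle_s\ge-C_s\|w\|_s^2$ for all large even $s$.

For example, $A=\kappa(-\Delta_g)^\alpha+b\cdot\nabla+Q$ is allowed for any $\kappa\ge0$, any $\alpha>0$, any vector field $b$, and any $Q$ bounded on every $H^s$. So is $A=0$. The drift need not be translation invariant or divergence free.

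A **fluid system** $(M,g,A)$ is the equation
$$\partial_tu+\nabla_uu+Au+\nabla\Pi=f^\sharp,\qquad \operatorname{div}u=0. \tag{2}$$
The force $f$ is a 1-form. The operator $A$ acts on divergence-free fields and satisfies (H2) for the Hodge Laplacian of $g$. This includes the Euler equations ($A=0$) and the usual versions of the Navier–Stokes equations.

Fix $T>0$ and a nonempty open set $W\subset M$. Let $\mathcal F$ be the set of smooth forces, compactly supported in $(0,T)\times W$, for which the smooth solution with zero initial value exists on $[0,T]$.

A **sensor** is a functional $\ell(\theta)=\theta(p)$ with $p\in M$. For fluids it is $\ell(u)=\xi(u(p))$ with $0\ne\xi\in T_p^*M$. The data consist of one number per experiment:
$$\Lambda:\mathcal F\to\mathbb R,\qquad \Lambda(f)=\ell(\text{solution at time }T).$$
When we compare two systems, $W$ is a common open subset of $M_1$ and $M_2$. Only its smooth structure is assumed known.

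### 1.2 Previous results

**Active scalars.** Li and Wang [LW] study (1) on $\mathbb T^2$ with a known $A=(-\Delta)^\alpha$, $\frac12<\alpha<1$. Their drift is bounded on $L^p$ and has the form
$$R\theta=\nabla^\perp K*\theta,\qquad K\in L^1(\mathbb T^2)\cap C^\infty(\mathbb T^2\setminus\{0\}),\qquad c|j|^{-1}\le\hat K(j)\le C|j|^{-1}\quad(j\neq 0). \tag{3}$$
They observe both $\theta$ and $R\theta$ on $(0,T)\times W$. Their theorem recovers $Rh$ outside $\overline W$, for $h$ supported outside $\overline W$. They note that they cannot recover the whole operator. Their method relies on unique continuation for the fractional Laplacian. I know of no stronger result for this problem.

**Fluids.** Kian, Oksanen and Zhao [KOZ] determine a compact manifold with boundary from the Navier–Stokes map $f\mapsto u(T)|_W$. They linearize and use the spectral theory of the Stokes operator, so viscosity is essential.

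For the Euler equations, linearizing the same map gives data of the type in the anisotropic Calderón problem. A solution of that problem for $n\ge3$ was recently announced [O]; we do not use it. For $n=2$ these linearized data cannot see a conformal factor outside $W$. With a single sensor outside $W$, they reduce to the gradient of one harmonic function on $W$.

**Small observation sets.** Recovery of a manifold from observations at one point [Tz, NOT], or from disjoint sources and receivers [FLO], is known for nonlinear wave equations. These works use the higher order linearization method of [KLU]. For the linear wave equation, uniqueness from disjoint sets depends on a spectral condition [Y].

### 1.3 New results

**Definition.** A **cell** of $R$ is an open set $U\ne\emptyset,M$ that is invariant under the flow of $Rh$ for every $h\in C_c^\infty(U)$. We call $R$ **irreducible** if it has no cell.

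**Theorem 1.** Let $(M_j,R_j,A_j)$, $j=1,2$, be scalar systems with irreducible drifts and with sensors at arbitrary points $p_j\in M_j$. Then $\Lambda_1=\Lambda_2$ if and only if there is a diffeomorphism $F:M_1\to M_2$ with $F(p_1)=p_2$ and
$$F|_W=\mathrm{id},\qquad F_*R_1=R_2F_*,\qquad F_*A_1=A_2F_*. \tag{4}$$

**Theorem 2.** Let $(M_j,g_j,A_j)$, $j=1,2$, be fluid systems with arbitrary sensors $(p_j,\xi_j)$. Then $\Lambda_1=\Lambda_2$ if and only if there is an isometry $F:M_1\to M_2$ with $F|_W=\mathrm{id}$, $F_*A_1=A_2F_*$, $F(p_1)=p_2$ and $F^*\xi_2=\xi_1$.

The equality $\Lambda_1=\Lambda_2$ includes $\mathcal F_1=\mathcal F_2$, so the data record which experiments blow up. This part of the hypothesis is automatic for globally regular systems, such as that of [LW] and the two-dimensional Euler and Navier–Stokes equations. If we observe on $W$, no information about blow-up is needed for any system.

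**Theorem 3.** Consider two scalar systems with $R_1$ irreducible, or two fluid systems. Suppose that for every $f\in\mathcal F_1\cap\mathcal F_2$ the two solutions agree on $W$ at time $T$. In the scalar case there is a diffeomorphism satisfying (4). In the fluid case there is an isometry $F$ with $F|_W=\mathrm{id}$ and $F_*A_1=A_2F_*$.

Irreducibility holds for the standard models.

**Proposition 4.** The following drifts are irreducible.

(a) Every classical pseudodifferential operator of order less than $1$ whose principal symbol $r(x,\zeta)$ is even or odd in $\zeta$, and for which $\zeta\mapsto\nu(r(x,\zeta))$ is nonconstant for each $x$ and each $0\ne\nu\in T_x^*M$.

(b) Every operator of the form (3).

Part (a) covers the generalized SQG drifts $\nabla^\perp(-\Delta_g)^{-\beta}$, $\beta>0$, on any oriented closed surface. It also covers the porous media drift $-P(\theta e_n)$ on $\mathbb T^n$, where $P$ is the Leray projection. These examples and the operators (3) satisfy (H1).

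**Corollary 5.** Assume $\Lambda_1=\Lambda_2$.

(a) If $M_j=\mathbb T^2$, $R_j$ has the form (3), and $A_j=(-\Delta)^{\alpha_j}$ with $\alpha_j>0$, then $R_1=R_2$ on the whole torus, $\alpha_1=\alpha_2$ and $p_1=p_2$.

(b) If $R_j=\nabla^\perp(-\Delta_{g_j})^{-\beta_j}$ on oriented surfaces, with $0<\beta_j\neq1$, then $\beta_1=\beta_2$ and the surfaces are isometric.

Part (a) gives the global determination left open in [LW], from much less data. The next result shows that irreducibility cannot be dropped, and that linearization at rest cannot prove Theorem 1.

**Proposition 6.**

(a) If $R$ satisfies (H1) and has a cell, then the conclusions of Theorems 1 and 3 fail for some $W$ and two systems with this drift.

(b) For a scalar system with $A=0$ and $p\notin W$, and any forces $f_1,\dots,f_m$, we have $\Lambda(\sum\varepsilon_if_i)=0$ for all sufficiently small $\varepsilon_i$.

These are uniqueness theorems. They use forces of unbounded size and give no stability estimate. Unlike [KOZ], we do not treat boundaries.

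### 1.4 Method

We drive both systems with the same force. We then study the space $H$ of directions in which the pair of states can be moved in arbitrarily short time. Equality of the data forces $H$ to be the graph of a linear isomorphism between the two state spaces. By transporting small blobs, we show that this isomorphism comes from a diffeomorphism.

Several ideas come from control theory. The use of a product system follows the uniqueness theory of minimal realizations [S]. The scaling and saturation formalism, including Proposition 9(i) and (ii), follows [AS] and [GHM]; the latter builds on work of Jurdjevic and Kupka. Carrying perturbations by a large auxiliary flow is the idea of Coron's return method [C]. The tangent ball argument in Section 6 is in the spirit of [B].

From analysis we use only standard tools: Hodge theory, the pseudodifferential calculus and Moser's product estimates [Ta].

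## 2. The forward problem

### 2.1 A common form

For open $U\subset M$, let $\mathcal T(U)$ denote the compactly supported functions on $U$ in the scalar case, and the compactly supported 1-forms in the fluid case. Define the state space $E$, a map $\omega$ and an integer $q$ as follows.

* **Scalars:** $E=C^\infty(M)$, $\omega(a)=a$ and $q=1$.
* **Fluids:** $E=\Omega^1(M)/dC^\infty(M)$, $\omega(a)=da$ and $q=2$. Put $Ra=P(a^\sharp)$. This identifies $E$ with the divergence-free fields, and we use it to transfer $A$, $\ell$ and the norms to $E$.

In both cases $E$ is a Fréchet space. Diffeomorphisms and Lie derivatives $\mathcal L_X$ act on $E$ and commute with $\omega$. We use the same letter for an element of $\mathcal T(U)$ and its class in $E$.

For fluids, cells are defined with $h\in\mathcal T(U)$. We show in Section 6 that the fluid operator $R$ is always irreducible.

Set
$$B(a,b)=\mathcal L_{Ra}b,\qquad L_ab=B(a,b)+B(b,a),\qquad N(a)=Aa+B(a,a).$$
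Then $N(a+b)=N(a)+N(b)+L_ab$. For vector fields $u,v$ we have
$$\mathcal L_uv^\flat+\mathcal L_vu^\flat=(\nabla_uv+\nabla_vu)^\flat+d\,g(u,v).$$
So in the fluid case $RL_ab=P(\nabla_uv+\nabla_vu)$, where $u=Ra$ and $v=Rb$. Both (1) and (2) therefore read
$$\theta'+N(\theta)=f.$$

The principal symbol of $P$ is the orthogonal projection $P_\zeta$ onto $\ker\zeta$. Thus the symbol of the fluid operator $R$ sends a covector $\alpha$ to the unique $y\in\ker\zeta$ with $g(y,\cdot)=\alpha$ on $\ker\zeta$. It determines $g$ on every hyperplane, and hence determines $g$. Consequently, for fluids,
$$\text{the map }\ \mathcal T(U)\ni h\mapsto Rh|_U\ \text{ determines }g|_U. \tag{5}$$

### 2.2 Wave packets

A *packet in $U$* is $h_\lambda=e^{i\lambda\phi}h$, where $h\in\mathcal T(U)$, $\phi$ is real, $d\phi\ne0$ on $\operatorname{supp}h$, and $\lambda\to\infty$. We insert packets only into linear statements, which extend to complex fields. We need three facts.

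**(W1)** If $Y$ is a vector field on $U$ and $\|\omega(\mathcal L_Yh_\lambda)\|_{L^2}=o(\lambda^q)$ for all packets in $U$, then $Y=0$. Indeed, the leading term is $(i\lambda)^q(Y\phi)e^{i\lambda\phi}$ times $h$ (scalars) or $d\phi\wedge h$ (fluids).

**(W2)** For fixed $a\in E$ and $\chi\in C^\infty(M)$, we have $\|\omega(\mathcal L_{\chi Rh_\lambda}a)\|_{L^2}\le C\|Rh_\lambda\|_{H^{q-1}}=o(\lambda^q)$.

**(W3)** If $\chi=1$ near $\operatorname{supp}h$, then $(1-\chi)Rh_\lambda\to0$ in $C^\infty$. This holds because the kernel of $R$ is smooth off the diagonal.

### 2.3 Existence and stability

**Lemma 7.** There is an even $s_0$ such that, for even $s\ge s_0$, the inequality in (H2) holds and
$$|\langle B(w,w),w\rangle_s|\le C_s\|w\|_{s_0}\|w\|_s^2,\qquad |\langle L_zw,w\rangle_s|\le C_s\|z\|_{s+1}\|w\|_s^2 .$$

*Proof.* Let $D^s=(1-\Delta)^{s/2}$, using the Hodge Laplacian on vector fields. This is a differential operator with scalar principal symbol. In the scalar case, the Leibniz rule and Moser's estimates give
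$$D^s(X\cdot\nabla b)=X\cdot\nabla D^sb+(D^sX)\cdot\nabla b+\rho,\qquad \|\rho\|_{L^2}\le C_s\big(\|X\|_{C^1}\|b\|_s+\|X\|_{s-1}\|b\|_{C^2}\big).$$
Take $(X,b)=(Rw,w)$, $(Rz,w)$ or $(Rw,z)$, and pair with $v=D^sw$. When $b=w$, integrate the first term by parts. Since $R$ loses at most one derivative, all terms are then bounded as claimed, except possibly $\int (D^sR''w\cdot\nabla b)\,v$.

The operator $D^sR''-R''D^s$ has order at most $s$. So it suffices to bound $\langle Qv,v\rangle_{L^2}$, where $Qv=R''v\cdot\nabla b$. The principal symbol of $Q$ is imaginary, so $Q+Q^*$ has order at most zero. Its $L^2$ operator norm is controlled by a fixed number of derivatives of $b$. Hence $|\langle Qv,v\rangle|\le C\|b\|_{s_0}\|v\|^2_{L^2}$ if $s_0$ is large.

In the fluid case, $P$ is self-adjoint and commutes with $D^s$. The claim follows from integration by parts and the Moser estimate
$$\|[D^s,\nabla_u]v\|_{L^2}\le C_s(\|u\|_{C^1}\|v\|_s+\|u\|_s\|v\|_{C^1}).\qquad\square$$

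Every limit we need is an instance of the problem
$$\psi'+\varepsilon N(\psi)+L_{z(t)}\psi=c(t),\qquad\psi(0)=a. \tag{6}$$
Here $0\le\varepsilon\le1$, and $z,c:[0,\tau]\to E$ are piecewise continuous. Solutions are continuous, piecewise $C^1$ curves in $E$.

**Lemma 8.**

(a) Problem (6) has a unique solution on an initial interval whose length depends only on $z$, $c$ and a bound for $\|a\|_{s_0}$. If $\varepsilon=0$, the solution exists on $[0,\tau]$.

(b) Suppose (6) has a solution $\psi$ on $[0,\tau]$, and $(\varepsilon_m,z_m,c_m,a_m)\to(\varepsilon,z,c,a)$ uniformly in $t$ in every norm. Then for large $m$ the corresponding solutions $\psi_m$ exist on $[0,\tau]$, and $\psi_m\to\psi$ in $C([0,\tau];E)$.

*Proof.* Use Galerkin approximations by eigenspaces of $\Delta$. By Lemma 7 they satisfy
$$\tfrac{d}{dt}\|\psi\|_s^2\le C_s(1+\varepsilon\|\psi\|_{s_0})\|\psi\|_s^2+C_s .$$
Taking $s=s_0$ gives a bound on an interval as described in (a). Gronwall's inequality then bounds all higher norms on the same interval, and the equation bounds the time derivatives. The Arzelà–Ascoli theorem gives a solution.

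For (b), the difference $w=\psi_m-\psi$ solves
$$w'+\varepsilon_mN(w)+L_{z_m+\varepsilon_m\psi}w=r_m,$$
where $r_m=c_m-c-(\varepsilon_m-\varepsilon)N(\psi)-L_{z_m-z}\psi$ tends to zero. As long as $\|w\|_{s_0}\le1$, Lemma 7 and Gronwall's inequality give
$$\|w(t)\|_s\le C_s\big(\|a_m-a\|_s+\sup\|r_m\|_s\big).$$
For large $m$ this keeps $\|w\|_{s_0}$ below $1$. So $\psi_m$ continues to $[0,\tau]$ by (a), and it converges. The same estimate gives uniqueness. $\square$

In particular, for each $k\in E$, the equation $\eta'+L_k\eta=0$ generates a group $e^{-tL_k}$, $t\in\mathbb R$, of continuous operators on $E$. Negative times correspond to replacing $k$ by $-k$. We record two facts.

**(D)** Let $G$ be a closed subspace invariant under this group, and let $c:\mathbb R\to G$ be continuous. Then a solution of $\eta'+L_k\eta=c$ that starts in $G$ stays in $G$. This follows from Duhamel's formula.

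**(T)** Let $\Phi_t$ be the flow of $Rk$. Then $\eta(t)=\Phi_{t*}a$ is the unique solution of $\eta'+\mathcal L_{Rk}\eta=0$ with $\eta(0)=a$. This equation can also be written $\eta'+L_k\eta=\mathcal L_{R\eta}k$.

## 3. Moving two systems at once

Take two systems of the same type that share $W$, and apply the same force to both. The state space is $E_1\times E_2$, with elements $a=(a_1,a_2)$. All operators act componentwise, and Section 2.3 applies to the product.

Let $\mathcal S_\tau(a)$ be the closure of the set of states reached from $a$ at some time $t\in[0,\tau)$, using a smooth force compactly supported in $(0,t)\times W$. Concatenating forces and using Lemma 8(b), we get
$$b\in\mathcal S_\tau(a)\ \Longrightarrow\ \mathcal S_\sigma(b)\subset\mathcal S_{\tau+\sigma}(a). \tag{7}$$
Write $a\rightsquigarrow b$ if $b\in\mathcal S_\tau(a)$ for every $\tau>0$. This relation is transitive, and $\{b:a\rightsquigarrow b\}$ is closed. Therefore
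$$H=\{h\in E_1\times E_2:\ a\rightsquigarrow a+sh\ \text{ for all }a\in E_1\times E_2\text{ and }s\in\mathbb R\}$$
is a closed linear subspace.

**Proposition 9.**

(i) $(h,h)\in H$ for every $h\in\mathcal T(W)$.

(ii) If $k\in H$, then $a\rightsquigarrow a-B(k,k)$ for all $a$.

(iii) Suppose $k\in H$ and $B(k,k)\in H$. Let
$$\Psi_ta=e^{-tL_k}a-\int_0^te^{-rL_k}Ak\,dr$$
be the flow of $\psi'+L_k\psi=-Ak$. Then $a\rightsquigarrow\Psi_ta$ and $e^{-tL_k}H=H$ for all $a$ and all $t\in\mathbb R$.

*Proof.* (i) Choose $\rho\in C_c^\infty(0,1)$ with integral $1$, and apply the force $\varepsilon^{-1}\rho(t/\varepsilon)h$. Then $\psi(t)=\theta(\varepsilon t)$ solves $\psi'+\varepsilon N(\psi)=\rho(t)(h,h)$. By Lemma 8, $\psi(1)\to a+(h,h)$ as $\varepsilon\to0$. The same applies to multiples of $h$.

(ii) Let $\psi_\varepsilon$ solve
$$\psi'+\varepsilon^2N(\psi)+L_{\varepsilon k}\psi=-B(k,k)-\varepsilon Ak,\qquad \psi(0)=a.$$
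By Lemma 8 it exists on $[0,1]$ for small $\varepsilon$, and $\psi_\varepsilon(1)\to a-B(k,k)$. The curve $\varepsilon^{-1}k+\psi_\varepsilon(t/\varepsilon^2)$ solves the unforced equation. Starting at $a$, add $\varepsilon^{-1}k$, wait for time $\varepsilon^2$, and subtract $\varepsilon^{-1}k$. By (7), $\psi_\varepsilon(1)\in\mathcal S_\tau(a)$ once $\varepsilon^2<\tau$. Now let $\varepsilon\to0$.

(iii) We first show that constant forces in $H$ may be used:
$$c\in H,\quad\theta'+N(\theta)=c\ \text{ on }[0,t],\quad \tau>t>0\quad\Longrightarrow\quad\theta(t)\in\mathcal S_\tau(\theta(0)). \tag{8}$$
Let $\sigma_m(r)=r-\frac tm\lfloor mr/t\rfloor$, which tends to zero uniformly. Solve
$$\psi_m'+N(\psi_m-\sigma_mc)=c,\qquad\psi_m(0)=\theta(0).$$
This is (6) with $\varepsilon=1$, $z=-\sigma_mc$ and right side $c-N(z)$. Hence $\psi_m$ exists on $[0,t]$ for large $m$, and $\psi_m(t)\to\theta(t)$.

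The curve $\psi_m-\sigma_mc$ solves the unforced equation between multiples of $t/m$. At these times it jumps by $(t/m)c\in H$, and it ends at $\psi_m(t)$. So $\psi_m(t)\in\mathcal S_\tau(\theta(0))$ by (7). This proves (8).

Now fix $t>0$, and let $\psi_\varepsilon$ solve
$$\psi'+\varepsilon N(\psi)+L_k\psi=-Ak,\qquad\psi(0)=a.$$
By Lemma 8, $\psi_\varepsilon(t)\to\Psi_ta$. The curve $\theta(r)=\varepsilon^{-1}k+\psi_\varepsilon(r/\varepsilon)$ solves
$$\theta'+N(\theta)=\varepsilon^{-2}B(k,k)\in H.$$
Add $\varepsilon^{-1}k$, use (8), and subtract $\varepsilon^{-1}k$. This shows that $\psi_\varepsilon(t)\in\mathcal S_\tau(a)$ once $\varepsilon t<\tau$. Thus $a\rightsquigarrow\Psi_ta$. Replacing $k$ by $-k$ gives negative $t$.

Finally, for $h\in H$ and any $a$ and $s$,
$$a\rightsquigarrow\Psi_{-t}a\rightsquigarrow\Psi_{-t}a+sh\rightsquigarrow\Psi_t(\Psi_{-t}a+sh)=a+s\,e^{-tL_k}h .$$
So $e^{-tL_k}H\subset H$ for all $t$. Equality follows from the group property. $\square$

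The operator $A$ cancels in the last display. This is why the type of dissipation plays no role.

## 4. The data determine the system up to a linear map

Let $\pi:E_1\times E_2\to E_1$ be the projection.

**Lemma 10 (spreading).** Let $R_1$ be irreducible. Let $G\subset E_1\times E_2$ be a closed subspace such that:

1. $(h,h)\in G$ for all $h\in\mathcal T(W)$;
2. $\pi$ is injective on $G$;
3. $G$ is invariant under the group $e^{-tL_k}$ whenever $k\in G$ and $B_1(k_1,k_1)\in\pi G$.

Then $G$ is the graph of a continuous linear map $E_1\to E_2$.

*Proof.* Let $U$ be the union of all open $O\subset M_1$ with $\mathcal T(O)\subset\pi G$. Then $W\subset U$. By a partition of unity, $\mathcal T(U)\subset\pi G$.

Take $k_1,h_1\in\mathcal T(U)$, with lifts $k,h\in G$. For every vector field $X$ on $M_1$ we have $\mathcal L_Xk_1\in\mathcal T(U)$. Let $\gamma(X)\in G$ be its unique lift. The map $\gamma$ is linear and has closed graph, so it is continuous. Taking $X=R_1k_1$ shows that hypothesis 3 applies to $k$.

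Let $\Phi_t$ be the flow of $R_1k_1$, and solve
$$\eta'+L_k\eta=\gamma(R_1\Phi_{t*}h_1),\qquad\eta(0)=h.$$
By (D), $\eta(t)\in G$. By (T) and uniqueness, $\eta_1(t)=\Phi_{t*}h_1$.

Hence $\mathcal T(\Phi_tU)\subset\pi G$, and so $\Phi_tU\subset U$ for all $t$. Since $R_1$ has no cell, $U=M_1$ and $\pi G=E_1$. The closed graph theorem finishes the proof. $\square$

**Lemma 11 (one sensor separates states).** Consider the product of an irreducible system with itself, and let $\ell$ be a sensor. Let $e\in E$. Suppose $\ell(b_1-b_2)=0$ whenever $(e,0)\rightsquigarrow(b_1,b_2)$. Then $e=0$.

*Proof.* The intersection of $H$ with the diagonal satisfies the hypotheses of Lemma 10, by Proposition 9(i) and (iii). So $H$ contains the diagonal.

Proposition 9(iii) now applies to $(k,k)$ for every $k\in E$. The corresponding flow $\Psi_t$ acts on the difference $b_1-b_2$ by $e^{-tL_k}$. Let $I\subset E$ be the smallest closed subspace that contains $e$ and is invariant under all these groups. Then $\ell(I)=0$. Differentiating in $t$ gives $L_kI\subset I$ for all $k$. We show that $I=0$.

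*Step 1: $\omega(b)(p)=0$ for all $b\in I$.* For scalars this is just $\ell(I)=0$.

For fluids put $v=Rb$. If $w$ is divergence free, so is $[v,w]$. Hence $RI$ contains
$$P(\nabla_vw+\nabla_wv)=\nabla_vw+(2P-1)\nabla_wv. \tag{9}$$
Let $0\neq\zeta\in T_p^*M$ and $y\in\ker\zeta$. Take $w=P(e^{i\lambda\phi}Y)$, where $\phi(p)=0$, $d\phi(p)=\zeta$, and $Y$ is supported near $p$ with $Y(p)=y$. By the symbol expansion of $P$, the value of (9) at $p$ is
$$i\lambda\,\zeta(v(p))\,y+O(1).$$
Since $\ell(I)=0$, we get $\zeta(v(p))\,\xi(y)=0$. If $\zeta$ is not parallel to $\xi$, we can choose $y$ with $\xi(y)\ne0$. Such $\zeta$ are dense, so $v(p)=0$.

This holds for every element of $RI$. In particular (9) vanishes at $p$. Also $\nabla_vw(p)=0$, since $v(p)=0$. Letting $\lambda\to\infty$ in (9) now gives $(2P_\zeta-1)\nabla_yv=0$. The map $2P_\zeta-1$ is a reflection, and every $y$ lies in some $\ker\zeta$. So $\nabla v(p)=0$, and $db(p)=dv^\flat(p)=0$.

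*Step 2: $\omega(b)=0$ on $M$ for all $b\in I$.* Let $Z$ be the set of common zeros of all $\omega(b)$, $b\in I$. It is closed and contains $p$.

Let $k\in\mathcal T(M\setminus Z)$, and let $\Phi_t$ be the flow of $Rk$. There is $\delta>0$ such that $\Phi_tZ$ misses $\operatorname{supp}k$ for $|t|\le\delta$. For $b\in I$, the curve $\eta=e^{-tL_k}b$ satisfies
$$\partial_t\omega(\eta)+\mathcal L_{Rk}\omega(\eta)=-\mathcal L_{R\eta}\omega(k).$$
The right side vanishes off $\operatorname{supp}k$. So $\omega(\eta(t))$ vanishes on $\Phi_tZ$ for $|t|\le\delta$.

Since $e^{-tL_k}I=I$, we get $\Phi_tZ\subset Z$ for these $t$, and then for all $t$. If $M\setminus Z$ were nonempty, it would be a cell. Thus $Z=M$.

*Step 3.* For scalars, Step 2 says $I=0$. For fluids, let $b\in I$ and let $h$ be any 1-form. Apply Step 2 to $b$ and to $L_hb$. This gives $0=d(L_hb)=d(\mathcal L_{Rb}h)$. By (W1), $Rb=0$, so $b=0$. $\square$

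The first paragraph of this proof also shows that every irreducible system is approximately controllable in $C^\infty$, in arbitrarily short time, by forces in $W$.

We return to two different systems. A force supported in $(0,t)\times W$, with $t<T$, can be delayed by $T-t$. The equations are autonomous and start from rest, so the solution is delayed by the same amount. Hence the hypotheses of Theorems 1–3 at time $T$ imply the same hypotheses at all earlier times.

**Proposition 12.** In the setting of Theorem 1 or 2, assume $\Lambda_1=\Lambda_2$. Then $H$ is the graph of a continuous linear bijection $J:E_1\to E_2$, and $\ell_2J=\ell_1$. Moreover, $B(k,k)\in H$ and $Ak\in H$ for all $k\in H$.

*Proof.* By the preceding remark and continuity,
$$\ell_1(b_1)=\ell_2(b_2)\qquad\text{for }b\in\mathcal S_T(0). \tag{10}$$

We claim that $0\rightsquigarrow(0,e)$ implies $e=0$. Take $t<T$ and a force for which system 2 has solutions $\theta_2^e$ and $\theta_2^0$ on $[0,t]$, starting from $e$ and $0$. Since $\mathcal F_1=\mathcal F_2$, system 1 has a solution $\theta_1^0$ on $[0,t]$ with this force, starting from $0$.

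By (7), both $(\theta_1^0(t),\theta_2^0(t))$ and $(\theta_1^0(t),\theta_2^e(t))$ lie in $\mathcal S_T(0)$. By (10), $\ell_2(\theta_2^e(t)-\theta_2^0(t))=0$. This identity passes to limits. Lemma 11, applied to system 2, gives $e=0$.

The claim shows that $\pi$ is injective on $H$. It also gives
$$0\rightsquigarrow b\ \text{ and }\ b_1\in\pi H\quad\Longrightarrow\quad b\in H, \tag{11}$$
because we can subtract from $b$ the element of $H$ with the same first component.

Suppose $k\in H$ and $B_1(k_1,k_1)\in\pi H$. By Proposition 9(ii) and (11), $B(k,k)\in H$. By Proposition 9(iii), $H$ is invariant under $e^{-tL_k}$. So Lemma 10 applies to $G=H$, and $H$ is the graph of a continuous map $J:E_1\to E_2$. Exchanging the systems shows that $J$ is bijective. Equation (10) gives $\ell_2J=\ell_1$.

Now $\pi H=E_1$, so $B(k,k)\in H$ for every $k\in H$. By Proposition 9(iii) and (11), $\Psi_t0\in H$. Differentiating at $t=0$ gives $Ak\in H$. $\square$

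## 5. Construction of the diffeomorphism

We prove the three theorems together, distinguishing two cases.

* **Case P** (point data, Theorems 1 and 2). Assume $\Lambda_1=\Lambda_2$, and put $V=H$.
* **Case L** (local data, Theorem 3). Let $V$ be the closed linear span of $\mathcal S=\bigcup_{\tau<T}\mathcal S_\tau(0)$.

In both cases the following hold.

**(V1)** $H\subset V$, $AH\subset V$, and $L_hV\subset V$ for $h\in H$.

**(V2)** If $k\in H$ and $B(k,k)\in H$, then $e^{-tL_k}$ preserves both $H$ and $V$.

In Case P these follow from Proposition 12, polarization, and Proposition 9(iii).

In Case L, the set $\mathcal S$ is stable under $\rightsquigarrow$ by (7), so $\mathcal S+H\subset\mathcal S$. The unforced solution starting at $a\in\mathcal S$ stays in $\mathcal S$ for a short time, so $N(a)\in V$. Now use Proposition 9(iii) and the identities
$$L_ha=N(a+h)-N(a)-N(h),\qquad 2Ah=N(h)-N(-h),\qquad e^{-tL_k}a=\Psi_ta-\Psi_t0$$
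for $a\in\mathcal S$. Extend to $V$ by linearity and continuity.

A **matching** is a diffeomorphism $F:U_1\to U_2$ between open subsets of $M_1$ and $M_2$ such that:

**(M1)** $\tilde h:=(h,F_*h)\in H$ for all $h\in\mathcal T(U_1)$.

**(M2)** In Case L only: $F_*\omega(a_1)=\omega(a_2)$ on $U_2$ for all $a\in V$.

The identity of $W$ is a matching. Property (M1) is Proposition 9(i). For scalars, (M2) follows directly from the data. For fluids, the data in Case L give $R_1a_1=R_2a_2$ on $W$ for $a\in V$. Taking $a=(h,h)$ and using (5), we get $g_1=g_2$ on $W$. Then $da_j=d(R_ja_j)^\flat$ gives (M2).

**Lemma 13 (gluing).** The union of all matchings is a matching.

*Proof.* Let $F$ and $F'$ be matchings defined at $x$. Take $h$ supported in a small neighbourhood of $x$, with $\omega(h)(x)\ne0$. By (M1),
$$(0,\,F_*h-F'_*h)\in H.$$
In Case P this element is zero, because $H$ is a graph. In Case L, (M2) shows that $\omega(F_*h-F'_*h)$ vanishes on the range of $F$. In either case $\omega(F'_*h)$ is nonzero at $F(x)$. So $F(x)\in F'(\operatorname{supp}h)$. Shrinking the support gives $F(x)=F'(x)$.

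The same argument applies to the inverses. The union is therefore a well-defined injective local diffeomorphism. It satisfies (M1) by a partition of unity, and (M2) is a local condition. $\square$

**Lemma 14 (velocities agree).** If $F:U_1\to U_2$ is a matching and $a\in V$, then $F_*(R_1a_1)=R_2a_2$ on $U_2$.

*Proof.* Use $F$ to identify $U_1$ and $U_2$ with one set $U$. Put $Y=R_2a_2-R_1a_1$ on $U$. Let $h_\lambda$ be a packet in $U$, and let $\chi\in C_c^\infty(U)$ equal $1$ near its support. Set
$$c_\lambda=\mathcal L_{R_1a_1}h_\lambda+\mathcal L_{\chi R_1h_\lambda}a_1\in\mathcal T(U),$$
where in the fluid case we fix a 1-form representing $a_1$.

By (V1) and (M1), the element $b=L_{\tilde h_\lambda}a-\tilde c_\lambda$ lies in $V$. Its components are
$$b_1=\mathcal L_{(1-\chi)R_1h_\lambda}a_1,\qquad b_2=\mathcal L_Yh_\lambda+\mathcal L_{R_2h_\lambda}a_2-\mathcal L_{\chi R_1h_\lambda}a_1 .$$
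By (W3), $b_1\to0$ in $E_1$. In Case P it follows that $b_2=Jb_1\to0$. In Case L we have $\omega(b_2)=\omega(b_1)$ on $U$. In either case $\omega(b_2)\to0$ uniformly on the support of the packet.

By (W2), $\|\omega(\mathcal L_Yh_\lambda)\|_{L^2}=o(\lambda^q)$. By (W1), $Y=0$. $\square$

**Lemma 15 (transport).** Let $F:U_1\to U_2$ be a matching. Let $k_1\in\mathcal T(U_1)$ and $k_2=F_*k_1$, and let $\Phi^j_t$ be the flow of $R_jk_j$. Then, for every $t$,
$$F_t=\Phi^2_t\circ F\circ\Phi^1_{-t}:\ \Phi_t^1U_1\to\Phi_t^2U_2$$
is a matching.

*Proof.* Put $k=(k_1,k_2)\in H$. For a vector field $X$ on $M_1$, define
$$\gamma(X)=(\mathcal L_Xk_1,\ F_*\mathcal L_Xk_1).$$
This lies in $H$ by (M1), and it depends continuously on $X$. Lemma 14 gives
$$\gamma(R_1b_1)=B(b,k)\qquad\text{for all }b\in V. \tag{12}$$
In particular $B(k,k)\in H$, so (V2) applies to $k$.

Given $a\in V$, solve
$$\eta'+L_k\eta=\gamma(R_1\Phi^1_{t*}a_1),\qquad\eta(0)=a.$$
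By (D), $\eta(t)\in V$, and $\eta(t)\in H$ if $a\in H$. By (T) and uniqueness, $\eta_1(t)=\Phi^1_{t*}a_1$. So by (12) the right side of the equation equals $B(\eta,k)$. Applying (T) to the second component gives $\eta_2(t)=\Phi^2_{t*}a_2$.

Thus the group $(\Phi^1_{t*},\Phi^2_{t*})$ preserves $H$ and $V$. Invariance of $H$ gives (M1) for $F_t$, and invariance of $V$ gives (M2). $\square$

**Proof of Theorems 1, 2 and 3.** Let $F:U_1\to U_2$ be the union of all matchings. It extends the identity of $W$. By Lemma 15, $U_1$ is invariant under the flow of $R_1k_1$ for every $k_1\in\mathcal T(U_1)$. Since $R_1$ has no cell, $U_1=M_1$. Then $U_2$ is open and compact, so $U_2=M_2$. Thus $F:M_1\to M_2$ is a diffeomorphism.

By (M1), $H$ contains the graph of $F_*:E_1\to E_2$. Lemma 14 then gives $F_*R_1=R_2F_*$. For fluids, (5) shows that $F$ is an isometry.

Next, $V$ equals the graph of $F_*$. In Case P this holds because $V=H$ is a graph. In Case L it follows from (M2) for scalars. For fluids it follows from Lemma 14 and the injectivity of $R_2$. The inclusion $AH\subset V$ now says that $F_*A_1=A_2F_*$.

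In Case P we also have $\ell_1=\ell_2F_*$. Test this on functions, or divergence-free fields, supported near $p_1$. These take arbitrary values at $p_1$. We obtain $F(p_1)=p_2$ and, for fluids, $F^*\xi_2=\xi_1$.

Conversely, a map $F$ as in Theorem 1 or 2 carries solutions to solutions with the same force and the same sensor reading. So $\Lambda_1=\Lambda_2$. $\square$

## 6. Irreducibility and sharpness

**Proof of Proposition 4, and of irreducibility for fluids.** Suppose $U$ is a cell. Since $M$ is connected, $\partial U\neq\emptyset$. In a chart near a boundary point, choose a Euclidean ball $\Omega\subset U$ whose boundary contains a point outside $U$. Choose the coordinates $y$ so that this point is $0$ and the inner normal there is $e_n$.

For $h\in\mathcal T(\Omega)$, the trajectory of $Rh$ through $0$ cannot enter $\Omega$ in either time direction. So the $n$-th component of $Rh(0)$ vanishes. If $\varphi\in\mathcal T(\{y_n>0\})$, then $\varphi(\cdot/\varepsilon)$ is supported in $\Omega$ for small $\varepsilon$. Hence
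$$\big(R[\varphi(\cdot/\varepsilon)]\big)^n(0)=0\qquad\text{for small }\varepsilon. \tag{13}$$

We use the following observation, with $\hat\varphi(\zeta)=\int e^{-iy\cdot\zeta}\varphi\,dy$.

$(*)$ *Let $\sigma$ be a polynomially bounded measurable function on $\mathbb R^n$ that is even or odd. Suppose $\int\sigma\hat\varphi=0$ for all $\varphi\in C_c^\infty(\{y_n>0\})$. Then $\partial_{\zeta_n}^m\sigma=0$ for some $m$.*

Indeed, $\hat\sigma$ vanishes on $\{y_n>0\}$, and by parity on $\{y_n<0\}$. A tempered distribution supported in $\{y_n=0\}$ is annihilated by a power of $y_n$.

*Part (a).* Let $\mu$ be the order of $R$, and put $\rho(\zeta)=r^n(0,\zeta)$. Choose an integer $l\geq0$ with $l+\mu>0$. Apply (13) to $\partial_n^l\varphi$, multiply by $\varepsilon^\mu$, and let $\varepsilon\to0$. The rescaled full symbol is bounded by $C(\varepsilon+|\zeta|)^\mu$ and converges to $\rho$. By dominated convergence, $\sigma=\zeta_n^l\rho$ satisfies the hypotheses of $(*)$. Therefore
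$$\zeta_n^l\rho(\zeta)=\sum_{j<m}c_j(\zeta')\,\zeta_n^j,\qquad\zeta=(\zeta',\zeta_n).$$
Interpolation at $\zeta_n=1,\dots,m$ shows that each $c_j$ is smooth on $\mathbb R^{n-1}$. Since $\rho$ is smooth near $(\zeta',0)$ for $\zeta'\ne0$, we have $c_j=0$ for $j<l$.

So $\rho$ extends smoothly to $\mathbb R^n$. A smooth function that is homogeneous of degree less than $1$ is constant. This contradicts the hypothesis.

*Fluids.* Apply the same argument to forms $\varphi\,dy_n$. With $\nu=dy_n$, the relevant symbol is
$$\rho(\zeta)=|\nu|_g^2-\langle\nu,\zeta\rangle_g^2/|\zeta|_g^2 .$$
It is even, nonconstant and of degree zero, so we reach the same contradiction.

*Part (b).* Keep the standard coordinates on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, and call the inner normal $\nu$. For $\varphi$ supported in $\{y\cdot\nu>0\}$, equation (13) reads
$$\varepsilon^2\sum_{j\ne0}(\nu\cdot j^\perp)\,\hat K(j)\,\hat\varphi(2\pi\varepsilon j)=0.$$
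Since $K$ and $\hat K$ are real, $\hat K$ is even. By (3), the measures $\varepsilon^2\sum_{j\neq 0}|j|\hat K(j)\,\delta_{2\pi\varepsilon j}$ converge vaguely along a subsequence to $b(\zeta)\,d\zeta$. Here $b$ is even and lies between two positive constants.

The function $\hat\varphi(\zeta)\,\nu\cdot\zeta^\perp/|\zeta|$ is bounded, rapidly decreasing and continuous off $0$. So we may pass to the limit. It follows that $\sigma=b(\zeta)\,\nu\cdot\zeta^\perp/|\zeta|$ satisfies the hypotheses of $(*)$ in the direction $\nu$.

Thus $\sigma$ is a polynomial on almost every line parallel to $\nu$. It tends to zero at infinity on these lines, so $\sigma=0$ almost everywhere. This contradicts $b>0$. $\square$

**Proof of Corollary 5.** Let $F$ be the diffeomorphism given by Theorem 1.

(a) The map $F$ conjugates $(-\Delta)^{\alpha_1}$ to $(-\Delta)^{\alpha_2}$. Comparing principal symbols shows that $\alpha_1=\alpha_2$ and that $F$ is an isometry. An isometry fixing $W$ pointwise is the identity. So $R_1=R_2$ and $p_1=p_2$.

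(b) Identify the surfaces by $F$. The symbols $i\zeta^\perp|\zeta|^{-2\beta_j}$, computed in the two metrics, agree. So $\beta_1=\beta_2=\beta$, and $|\zeta|_{g_1}/|\zeta|_{g_2}$ does not depend on $\zeta$. Thus $g_2=cg_1$ for a positive function $c$. This change of metric multiplies the symbol by $c^{\beta-1}$. Since $\beta\neq1$, we get $c=1$. $\square$

**Proof of Proposition 6.** Let $\theta$ solve (1) with $A=0$ and $\theta(0)=0$. Let $\Phi_{t,s}$ be the flow of $R\theta$ from time $s$ to time $t$. Let $C\subset W$ be a compact set containing the spatial support of $f$. By the method of characteristics, $\theta(t)$ is supported in the compact set
$$C_t=\bigcup_{0\le s\le t}\Phi_{t,s}C.$$

(b) As the $\varepsilon_i$ tend to zero, Lemma 8 shows that the solution exists on $[0,T]$ and that $R\theta\to0$ uniformly. So $C_T\subset W$ for small $\varepsilon_i$, and $\theta(T,p)=0$.

(a) Let $U$ be a cell. Choose $W\subset U$ and $p\notin U$. We claim that $C_t\subset U$ as long as the solution exists.

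This condition is open in $t$ and holds at $t=0$. Suppose it holds for $t<t_0$. Then the flow of each frozen field $R\theta(t)$, $t<t_0$, preserves the closed set $M\setminus U$. Approximate $R\theta$ by fields that are piecewise constant in time. In the limit, the backward flows $\Phi_{s,t_0}$ map $M\setminus U$ into itself. Hence $C_{t_0}\subset U$, which proves the claim.

In particular $\theta(t,p)=0$. So $\theta$ also solves (1) with $A_2\theta=\theta(p)\cdot1$, and this operator satisfies (H2). By Lemma 8, the systems $(M,R,0)$ and $(M,R,A_2)$ have the same maximal solution from rest for every force in $W$. Their data therefore agree. But $A_2\ne0$ is not conjugate to $0$. $\square$

## References

[AS] A. Agrachev, A. Sarychev, *Navier–Stokes equations: controllability by means of low modes forcing*, J. Math. Fluid Mech. 7 (2005).

[B] J.-M. Bony, *Principe du maximum, inégalité de Harnack et unicité du problème de Cauchy pour les opérateurs elliptiques dégénérés*, Ann. Inst. Fourier 19 (1969).

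[C] J.-M. Coron, *On the controllability of 2-D incompressible perfect fluids*, J. Math. Pures Appl. 75 (1996).

[FLO] A. Feizmohammadi, M. Lassas, L. Oksanen, *Inverse problems for non-linear hyperbolic equations with disjoint sources and receivers*, arXiv:2006.12158.

[GHM] N. Glatt-Holtz, D. Herzog, J. Mattingly, *Scaling and saturation in infinite-dimensional control problems with applications to stochastic partial differential equations*, arXiv:1706.01997.

[KLU] Y. Kurylev, M. Lassas, G. Uhlmann, *Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations*, Invent. Math. 212 (2018).

[KOZ] Y. Kian, L. Oksanen, Z. Zhao, *Inverse problem for the geometric Navier–Stokes equations*, arXiv:2602.08644.

[LW] L. Li, W. Wang, *A Calderón type inverse problem for the active scalar equations with fractional dissipation*, arXiv:2412.03868.

[NOT] M. Nursultanov, L. Oksanen, L. Tzou, *Determining Lorentzian manifold from non-linear wave observation at a single point*, arXiv:2310.06925.

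[O] OpenAI, *Smooth anisotropic uniqueness in the Calderón problem from one boundary patch*, preprint, September 2026, github.com/openai/math.

[S] H. Sussmann, *Existence and uniqueness of minimal realizations of nonlinear systems*, Math. Systems Theory 10 (1977).

[Ta] M. Taylor, *Partial Differential Equations I–III*, Springer, Chapters 5, 7 and 13.

[Tz] L. Tzou, *Determining Riemannian manifolds from nonlinear wave observations at a single point*, arXiv:2102.01841.

[Y] L. Ylinen, *Uniqueness and nonuniqueness in the disjoint data inverse problem: a sharp spectral threshold*, arXiv:2610.00871.
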